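\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,microtype}
\usepackage[dvipsnames]{xcolor}
\usepackage[shortlabels]{enumitem}
\setlist{topsep=0.5ex,itemsep=0ex,parsep=0.7ex}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks,allcolors=black]{hyperref}
\newcommand{\defn}[1]{\textcolor{Maroon}{\emph{#1}}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\outdeg}{out}
\DeclareMathOperator{\indeg}{in}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TW}{\textsc{Treewidth}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{clm}{Claim}

\begin{document}
\title{\bf Treewidth is NP-Hard\\ Two Vertices Away from Planarity}
\author{Claude}
\date{Autonomous unpublished manuscript}
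\maketitle

\begin{abstract}
We prove that computing treewidth is NP-hard on graphs that become planar after deleting two vertices, and hence on $K_7$-minor-free graphs. More generally, fix $a\geq2$. Given a graph $G$, a set $A$ of $a$ vertices such that $G-A$ is planar, and an optimal tree-decomposition of $G-A$, it is NP-hard to tell whether the vertices in $A$ increase the treewidth by $0$ or by at least $a-1$. They never increase it by more than $a$. Consequently, for each $t\geq7$, it is NP-hard to approximate the treewidth of $K_t$-minor-free graphs with additive error $t-7$. We also show that weighted treewidth is NP-hard on apex graphs, even when the apex has weight 2 and all other vertices have weight 1.
\end{abstract}

\section{Introduction}

Excluding a minor imposes a great deal of structure on the optimal tree-decompositions of a graph. This paper asks whether that structure allows one to find them efficiently, and shows that it does not, even for graphs that are very nearly planar.

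A \defn{tree-decomposition} of a graph\footnote{Graphs are finite, simple and undirected, except for one directed multigraph in Section~\ref{Heaps}. A \defn{minor} of $G$ is a graph obtained, up to isomorphism, by contracting edges in a subgraph of $G$. A class is \defn{minor-closed} if it contains all minors of its members, and \defn{proper} if it omits some graph.} $G$ is a family $(B_x:x\in V(T))$ of subsets of $V(G)$, called \defn{bags}, indexed by the nodes of a tree $T$, such that:
\begin{itemize}
\item the ends of each edge of $G$ lie in a common bag, and
\item the nodes whose bags contain any given vertex of $G$ form a non-empty subtree of $T$.
\end{itemize}
Its \defn{width} is the maximum size of a bag minus 1. The \defn{treewidth} $\tw(G)$ is the least possible width, and a tree-decomposition attaining it is \defn{optimal}. The problem \TW{} asks, given $G$ and $k$, whether $\tw(G)\leq k$.

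Arnborg, Corneil and Proskurowski~\cite{ACP87} proved that \TW{} is NP-complete. It remains so for graphs of maximum degree 9~\cite{BT97} and for cubic graphs~\cite{Cubic}, and treewidth is also hard to approximate~\cite{Bonnet24,Bonnet26}. None of these results applies to a proper minor-closed class, and we know of no published hardness result that does. The planar case is a long-standing question; see \cite[Question~3]{Kuhn26} for a recent statement. Related parameters point in both directions. On planar graphs, branchwidth can be computed in polynomial time~\cite{ST94}, whereas pathwidth~\cite{MS88} and treedepth~\cite{Kuhn26} are NP-hard.

There are several reasons to hope that excluding a minor makes \TW{} tractable. Feige, Hajiaghayi and Lee~\cite{FHL08} gave a constant-factor approximation for each proper minor-closed class, and Marx, Pilipczuk and W\k{e}grzycki~\cite{MPW26} made the factor independent of the class. On the structural side, Hendrey and Wood~\cite{HW26} showed that graphs in such a class have optimal tree-decompositions whose bags induce subgraphs of bounded treewidth. Hendrey, Hickingbotham, Hodor and Wood~\cite{HHHW26} obtained bags of bounded pathwidth on each fixed surface, and described the bags explicitly in the planar case.

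A graph is \defn{$a$-apex} if it can be made planar by deleting at most $a$ vertices, and \defn{apex} if it is $1$-apex. The $a$-apex graphs form a minor-closed class that omits $K_{a+5}$. Our first result says that two apex vertices suffice for hardness.

\begin{thm}\label{TwoApex}
\TW{} is NP-complete on $2$-apex graphs, and thus on $K_7$-minor-free graphs.
\end{thm}

This is the first case of a theorem about any number of apex vertices. For every set $A$ of $a$ vertices in a graph $G$,
\begin{equation}\label{Trivial}
\tw(G-A)\leq\tw(G)\leq\tw(G-A)+a.
\end{equation}
We show that when $G-A$ is planar, almost nothing beyond \eqref{Trivial} can be determined efficiently, even if the planar part of the problem has already been solved.

\begin{thm}\label{Main}
Fix an integer $a\geq2$. Given a graph $G$, an independent set $A$ of $a$ vertices such that $G-A$ is planar with maximum degree at most $4$, and an optimal tree-decomposition of $G-A$, it is NP-hard to distinguish between
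\[\tw(G)=\tw(G-A)\qquad\text{and}\qquad\tw(G)\geq\tw(G-A)+a-1.\]
\end{thm}

By \eqref{Trivial}, the gap $a-1$ is within 1 of the largest possible. Moreover, it cannot be raised to $a$ unless \TW{} is NP-hard on apex graphs. Indeed, if $\tw(G)-\tw(G-A)\in\{0,a\}$, then one can tell which case holds by restoring a single vertex of $A$ to $G-A$ and computing the treewidth.

An algorithm approximates treewidth with \defn{additive error} $c$ if it returns a number between $\tw(G)$ and $\tw(G)+c$. If a graph $H$ is not $a$-apex, then every $a$-apex graph is $H$-minor-free. Theorem~\ref{Main} therefore gives the following.

\begin{cor}\label{Additive}
Let $a\geq2$ and let $H$ be a graph that is not $a$-apex. Then it is NP-hard to approximate the treewidth of $H$-minor-free graphs with additive error $a-2$. In particular, for each $t\geq7$, additive error $t-7$ is NP-hard on $K_t$-minor-free graphs.
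\end{cor}

So while a single multiplicative error is achievable on every proper minor-closed class~\cite{MPW26}, no single additive error is, unless $\mathrm{P}=\mathrm{NP}$.

The hardness occurs at a structural boundary identified in \cite{HHHW26}. Write $H+\overline{K_2}$ for the graph obtained from $H$ by adding two non-adjacent vertices, both adjacent to all of $V(H)$. It is proved in \cite[Section~5]{HHHW26} that the bags of all refined tree-decompositions\footnote{One tree-decomposition \defn{refines} another if each bag of the first lies inside a bag of the second. A tree-decomposition is \defn{refined} if no bag lies inside a neighbouring bag, and it refines every tree-decomposition that refines it.} of graphs in a minor-closed class $\mathcal{C}$ have bounded treewidth exactly when $H+\overline{K_2}\notin\mathcal{C}$ for some planar graph $H$. For $a=2$, the graph $G$ in Theorem~\ref{Main} is a subgraph of $(G-A)+\overline{K_2}$. Hence:

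\begin{cor}
For every minor-closed class $\mathcal{C}$, the bags of all refined tree-decompositions of graphs in $\mathcal{C}$ induce subgraphs of bounded treewidth, or \TW{} is NP-complete on $\mathcal{C}$.
\end{cor}

The proof passes through a scheduling problem. Jobs raise or lower a common load, and each job tolerates only a certain load. Section~\ref{Heaps} shows that the treewidth of a planar graph can express this problem exactly, provided that the precedence constraints have a suitable planar form. Adding $a$ apex vertices then adds $a$ to the load throughout one window of time.

Section~\ref{Hardness} shows that this small surcharge is enough to make the problem hard. It pushes one pair of jobs out of the window, one to each side. This raises the load inside the window, which pushes out the next pair, and so on. The first pairs can each leave in two ways, and these choices encode variables. The remaining pairs test constraints on the variables. The tests read the variables only through the total load, so no wires need to cross. With two apex vertices, the chain reaction survives when the load varies by one unit, and that much variation suffices for a test. The proof of Theorem~\ref{TwoApex} is an elementary reduction from 3-colouring; the PCP theorem is used only when $a\geq3$. Section~\ref{Extensions} gives consequences for weighted treewidth and for running times.

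Our reduction says nothing about unweighted planar or apex graphs, and we close the introduction with the question that this leaves: Is \TW{} solvable in polynomial time on every minor-closed class that omits some 2-apex graph?

\section{Preliminaries}

For integers $x$ and $y$, let $[x,y]:=\{x,x+1,\dots,y\}$ and $[y]:=[1,y]$. Treewidth does not increase when taking minors. We also use the following standard facts about a tree-decomposition $(B_x:x\in V(T))$ of a graph $G$; see \cite[Chapter~12]{Diestel}.
\begin{enumerate}[(T1)]
\item Every clique lies in a bag. If some connected subgraphs of $G$ pairwise intersect, then one bag meets them all.
\item If $y$ lies on the path of $T$ between $x$ and $x'$, then $B_y$ meets every path of $G$ from $B_x$ to $B_{x'}$. In particular, $B_x\cap B_{x'}\subseteq B_y$.
\end{enumerate}

To \defn{attach a grid} to a set $S$ of $d\geq1$ vertices means to add a disjoint copy of the $d\times d$ grid, together with a perfect matching between its first row and $S$. The next lemma says that this has the same effect as making $S$ a clique. The idea of replacing cliques by grids is due to Bodlaender and Thilikos~\cite{BT97}; see also \cite{Cubic}.

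\begin{lem}\label{Grid}
Let $S$ be a set of $d\geq1$ vertices in a graph $G$. Let $G'$ be obtained from $G$ by making $S$ a clique, and let $G''$ be obtained from $G$ by attaching a grid to $S$. Then $\tw(G')\leq\tw(G'')\leq\max\{\tw(G'),d\}$.
\end{lem}

\begin{proof}
Let $W$ be the union of the grid and the matching. A \defn{spoke} is a column of the grid together with the vertex of $S$ matched to it.

Take an optimal tree-decomposition of $G''$. The unions of a spoke and a row are connected and pairwise intersect, so some bag $B$ meets them all. Thus $B$ meets every spoke or every row. A set of fewer than $d$ vertices misses some spoke and some row, and their union is a connected subgraph of $W$ meeting both $S$ and $B$. By Menger's Theorem, $W$ contains $d$ disjoint paths from $S$ to $B$. Each contains exactly one vertex of $S$. Making $B$ a clique does not increase the treewidth of $G''$, and contracting the paths then exhibits $G'$ as a minor. So $\tw(G')\leq\tw(G'')$.

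For the other inequality, regard $S$ as row $0$. Move from each row to the next, one spoke at a time, adding the new vertex before removing the old one. This gives a tree-decomposition of $W$, indexed by a path, with first bag $S$ and with bags of size at most $d+1$. Join its first bag to a bag containing $S$ in an optimal tree-decomposition of $G'$.
\end{proof}

\section{Heaps}\label{Heaps}

This section defines our scheduling problem and expresses it in terms of treewidth. The problem is a variant of sequencing to minimise the maximum cumulative cost~\cite{AK78}. Its precedence constraints form a heap of pieces in the sense of Viennot~\cite{Viennot86}.

A \defn{heap} with $p$ \defn{lanes} is a finite sequence of \defn{jobs}, at least two of which are \defn{marked}. Each job $j$ has a non-empty interval $I(j)\subseteq[p]$, an \defn{increment} $\delta(j)\in\{-1,0,1\}$, and an integer \defn{capacity} $\theta(j)\geq0$. Write $i\prec j$ if $i$ occurs before $j$ in the sequence and $I(i)\cap I(j)\neq\varnothing$. A \defn{schedule} is a linear order $<$ of the jobs such that $i<j$ whenever $i\prec j$.

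Fix a schedule. The \defn{load} of a job $j$ is
\[\lambda(j):=\sum_{i<j}\delta(i)+\min\{\delta(j),0\},\]
which is the smaller of the running totals just before and just after $j$. A job is \defn{early} if it comes strictly before all marked jobs, \defn{late} if it comes strictly after all marked jobs, and \defn{central} otherwise. For an integer $b\geq0$, the \defn{$b$-cost} of a job $j$ is $\lambda(j)-\theta(j)+b$ if $j$ is central, and is $\lambda(j)-\theta(j)$ otherwise. The $b$-cost of the schedule is the maximum $b$-cost of a job. Let $\opt_b(\HH)$ be the minimum $b$-cost of a schedule of a heap $\HH$.

\begin{thm}\label{Realise}
Let $a\geq1$, and let $\HH$ be a heap with $n$ jobs and $p$ lanes such that $\opt_0(\HH)\geq0$. Let $R:=4n+a+1+\max_j\theta(j)$. In time polynomial in $p$ and $R$, one can construct a planar graph $P$ with maximum degree at most $4$ and $O((p+n)pR^2)$ vertices, a set $U\subseteq V(P)$, and an integer $k=O(pR)$ with the following property.

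Let $b\in[0,a]$. Let $G$ be obtained from $P$ by adding a set $A$ of $b$ new vertices, all edges between $A$ and $U$, and any set of edges inside $A$. Then
\[\tw(G)=k+\opt_b(\HH).\]
Moreover, a schedule of minimum $b$-cost can be converted into an optimal tree-decomposition of $G$ in time polynomial in $p$ and $R$.
\end{thm}

We keep this notation for the rest of the section, and put
\[w:=8R,\qquad F:=4pw,\qquad K:=F+3w,\qquad k:=K-1.\]
Since no load exceeds $n$, we have $0\leq\opt_b(\HH)\leq n+a\leq R$.

\subsection{The Construction}

We first build a plane acyclic directed multigraph $D$. Draw $4p$ horizontal lines, called \defn{strands}, directed from left to right and numbered from bottom to top. Lane $\ell$ owns the strands in $[4\ell-3,4\ell]$. A \defn{gate} is a vertical line piece that joins some consecutive strands; once drawn, it is contracted to a single node.

At the far left, place a gate $s$ on all the strands. Then treat the jobs from left to right, in the order of the sequence. If the lanes in $I(j)$ own the strands in $[x,y]$, then place the following gates for $j$, in this order:
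\[\{x,x+1\},\ \dots,\ \{y-1,y\},\quad \{y-2,y-1,y\},\quad \{y-1,y\},\ \dots,\ \{x,x+1\}.\]
The gate on three strands is the \defn{main gate} $g_j$, and the others are \defn{small}. Finish with a gate $t$ on all the strands. Each strand is now a directed path from $s$ to $t$, whose edges we call \defn{segments}. Consecutive gates of a job share a strand, which implies:
\begin{equation}\label{Reach}
\text{if $i\prec j$, then there is a directed path from $g_i$ to $g_j$.}
\end{equation}

We obtain $D$ by replacing each segment with parallel \defn{arcs}. Begin with $w$ arcs for each segment, and adjust these numbers in two rounds. In both rounds, $y$ denotes the top strand of the job $j$ being treated.

In the first round, for each job $j$, add $\delta(j)$ to the number of arcs in every segment of strand $y$ after $g_j$. Each number changes by at most $n$ in total. Now
\begin{equation}\label{Flow}
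\outdeg(s)=F,\qquad \outdeg(g_j)-\indeg(g_j)=\delta(j),\qquad \outdeg(v)=\indeg(v)\ \text{ for small $v$},
\end{equation}
where $\indeg$ and $\outdeg$ denote in-degree and out-degree.

The second round preserves \eqref{Flow} and arranges that, for every job $j$,
\begin{equation}\label{Out}
\outdeg(g_j)=3w-\theta(j)+\min\{\delta(j),0\}.
\end{equation}
Let $\varepsilon_j$ be the required change in $\outdeg(g_j)$, so $|\varepsilon_j|\leq3n+\theta(j)+1$. Job $j$ has two small gates on $\{y-3,y-2\}$. Between these two gates, add $\varepsilon_j$ to each segment of strand $y-2$, and subtract $\varepsilon_j$ from the unique segment of strand $y-3$. This affects no gate of any other job. In the end, each segment consists of between $w-R$ and $w+R$ arcs.

For each marked job $j$, take a set $U_j$ of $a$ new elements, and let $U$ be the union of these sets. For each node $v$ of $D$, let $S_v$ consist of the arcs incident with $v$, together with $U_j$ if $v=g_j$ and $j$ is marked. We have $|S_s|,|S_t|\leq F+n$, and $|S_v|\leq6(w+R)+a$ for every other node $v$. Since $K\geq7w$, it follows that
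\begin{equation}\label{SmallSets}
|S_v|+a\leq K\quad\text{for every node $v$.}
\end{equation}

Define $P$ by starting with the edgeless graph on $E(D)\cup U$ and attaching a grid to each set $S_v$. Match the arcs in $S_v$ to the first row in their cyclic order around $v$. To draw $P$ in the plane, subdivide each arc of $D$, replace each node by its grid, and add the elements of $U$ as pendant vertices. So $P$ is planar, with maximum degree at most 4. The grids for $s$ and $t$ have $O(p^2R^2)$ vertices, and each of the other $O(np)$ grids has $O(R^2)$ vertices.

Let $Q$ be the graph obtained from $G$ by deleting all the grids and making each $S_v$ a clique. Applying Lemma~\ref{Grid} once for each node, and using \eqref{SmallSets},
\begin{equation}\label{GQ}
\tw(Q)\leq\tw(G)\leq\max\{\tw(Q),k\}.
\end{equation}
It remains to determine $\tw(Q)$.

\subsection{Schedules and Tree-Decompositions}

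\begin{lem}\label{Upper}
$\tw(Q)\leq k+\opt_b(\HH)$.
\end{lem}

\begin{proof}
Take a schedule of minimum $b$-cost. List $s$ first, then the gates job by job according to the schedule, keeping the gates of each job in their original order, and list $t$ last. Jobs that share a strand keep their relative order, so every arc points forwards in this list.

For each node $v$, let $B_v$ be the set of arcs whose tail is at or before $v$ and whose head is at or after $v$. Thus $B_v$ contains all arcs incident with $v$, and each arc lies in consecutive bags. We have $B_s=S_s$ and $B_t=S_t$. For any other node $v$, \eqref{Flow} gives
\[|B_v|=F+\sum_{g_i\text{ before }v}\delta(i)+\outdeg(v).\]
If $v=g_j$, then this equals $K+\lambda(j)-\theta(j)$ by \eqref{Out}. If $v$ is small, then it is at most $F+n+2(w+R)\leq K-a$.

Add $A$ to every bag from the main gate of the first marked job to the main gate of the last marked job, inclusive. So the bag of $g_j$ receives $A$ exactly when $j$ is central. For each marked job $j$, attach a leaf with bag $S_{g_j}\cup A$ to the bag of $g_j$. This is a tree-decomposition of $Q$. By \eqref{SmallSets} and the above estimates, each bag has size at most $K+\opt_b(\HH)$.
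\end{proof}

For the converse, we read a schedule along the path between bags containing the cliques $S_s$ and $S_t$. Two large cliques are used in a similar way in \cite{ACP87}. Here the decomposition need not be a path, and the main task is to show that no side branch can handle two jobs at once.

\begin{lem}\label{Lower}
$\tw(Q)\geq k+\opt_b(\HH)$.
\end{lem}

\begin{proof}
Let $(B_x:x\in V(T))$ be an optimal tree-decomposition of $Q$. By Lemma~\ref{Upper}, each bag has size at most $K+R$. By (T1), for each node $v$ of $D$ we may attach a new leaf $x_v$ with bag $S_v$ to a node of the original tree. Let $(y_0,\dots,y_r)$ be the path from $x_s$ to $x_t$. Define the \defn{time} $\pi(v)$ to be the index of the node of this path that is closest to $x_v$. Then $\pi(s)=0$ and $\pi(t)=r$, and all other times lie strictly between.

Fix a job $j$, and let $B$ be the bag at $y_{\pi(g_j)}$. Let $X$, $L$ and $Y$ be the sets of nodes of $D$ with time less than, equal to and greater than $\pi(g_j)$, respectively. So $s\in X$, $g_j\in L$ and $t\in Y$. By (T2), $B$ contains every arc whose ends lie in two different sets among $X,L,Y$.

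Write $e(Z,Z')$ for the number of arcs from $Z$ to $Z'$, and let $\delta(X):=\sum_{g_i\in X}\delta(i)$. By \eqref{Flow},
\[e(X,L)+e(X,Y)-e(L,X)-e(Y,X)=F+\delta(X).\]
Hence
\begin{equation}\label{Count}
|B\cap E(D)|\geq F+\delta(X)+e(L,Y)+e(Y,L)+2e(L,X)+2e(Y,X).
\end{equation}
Let $\kappa$ be the number of segments counted by the last four terms, where a segment entering $X$ counts twice. If $\kappa\geq4$, then
\[|B|\geq F-n+4(w-R)=K+4R-n>K+R,\]
which is impossible. So $\kappa\leq3$. On the other hand, every strand that meets $L$ has a segment leaving $L$, and three strands pass through $g_j$. These three segments must therefore all end in $Y$, and no other segment is counted. We conclude that:
\begin{enumerate}[(i)]
\item no arc goes from $L$ to $X$, or from $Y$ to $X\cup L$, and
\item only the three strands through $g_j$ meet $L$.
\end{enumerate}

Suppose that $L$ contains another main gate. By (ii), it lies on the same strands as $g_j$, say $y-2,y-1,y$. Between these two main gates, strand $y-2$ passes through a small gate on $\{y-3,y-2\}$. By (i), this small gate is in $L$, contradicting (ii). So $g_j$ is the only main gate in $L$.

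Since $j$ was arbitrary, the main gates have distinct times. Order the jobs by these times. If $i\prec j$, then $g_i\notin Y$ by \eqref{Reach} and (i). Thus this order is a schedule, and $\delta(X)=\sum_{i<j}\delta(i)$.

Next we show that $e(L,Y)\geq\outdeg(g_j)$. Let $L'$ be the set of nodes in $L$ reachable from $g_j$, including $g_j$. By (i), each arc leaving $L'$ ends in $Y$. Since $D$ is acyclic, each arc with both ends in $L'$ has its head in $L'\setminus\{g_j\}$, and this set consists of small gates. So by \eqref{Flow},
\[e(L,Y)\geq\sum_{v\in L'}\outdeg(v)-\sum_{v\in L'\setminus\{g_j\}}\indeg(v)=\outdeg(g_j).\]
With \eqref{Out} and \eqref{Count}, this gives $|B\cap E(D)|\geq K+\lambda(j)-\theta(j)$.

Finally, suppose that $j$ is central. Let $z$ and $z'$ be the first and last marked jobs. Then $\pi(g_z)\leq\pi(g_j)\leq\pi(g_{z'})$ and $\pi(g_z)\neq\pi(g_{z'})$. By (T2), $B$ meets every path from $U_z$ to $U_{z'}$. There are $b$ disjoint such paths in $Q[U\cup A]$, so $B$ contains at least $b$ vertices outside $E(D)$.

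In all cases, $|B|-K$ is at least the $b$-cost of $j$. Some job has $b$-cost at least $\opt_b(\HH)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Realise}]
By Lemmas~\ref{Upper} and~\ref{Lower}, $\tw(Q)=k+\opt_b(\HH)\geq k$. By \eqref{GQ}, $\tw(G)=\tw(Q)$. The proofs of Lemmas~\ref{Grid} and~\ref{Upper} construct an optimal tree-decomposition of $G$ explicitly from a schedule of minimum $b$-cost.
\end{proof}

\section{Hardness}\label{Hardness}

This section proves Theorems~\ref{TwoApex} and~\ref{Main}. Throughout, $a\geq2$ is fixed. We start with a constraint satisfaction problem, translate it into a problem about lists of deadlines, and translate that into a heap.

\subsection{Tests}

A \defn{test system} consists of a non-empty set $V$ of variables, an integer $q\geq2$, and a collection of \defn{tests}, each of which is a set of $a$ pairs from $V\times[q]$. An \defn{assignment} $\varphi\colon V\to[q]$ \defn{hits} the pair $(v,c)$ if $\varphi(v)=c$. The system is \defn{good} if some assignment hits at most one pair in each test. It is \defn{bad} if every assignment hits all $a$ pairs of some test.

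For $a\geq3$ we use the standard hardness result for label cover, which follows from the PCP theorem~\cite{ALMSS98,AS98} and the parallel repetition theorem~\cite{Raz98}. An instance is a bipartite graph with parts $V$ and $W$, with a map $f_{vu}\colon[q]\to[q]$ for each edge $vu$, where $v\in V$ and $u\in W$. A labelling $\varphi\colon V\cup W\to[q]$ \defn{satisfies} $vu$ if $f_{vu}(\varphi(v))=\varphi(u)$.

\begin{thm}[\cite{ALMSS98,AS98,Raz98}]\label{LabelCover}
For each $\varepsilon>0$ there exists $q$ such that it is NP-hard to distinguish instances in which some labelling satisfies all the edges from those in which no labelling satisfies more than an $\varepsilon$-fraction of the edges.
\end{thm}

\begin{lem}\label{Tests}
There exists $q$, depending only on $a$, for which it is NP-hard to distinguish good test systems from bad ones.
\end{lem}

\begin{proof}
First suppose that $a=2$. Given a graph $H$, let $V:=V(H)$ and $q:=3$. Introduce the test $\{(u,c),(v,c)\}$ for each $uv\in E(H)$ and $c\in[3]$. This system is good if $H$ is 3-colourable, and is bad otherwise.

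For $a\geq3$, apply Theorem~\ref{LabelCover} with $\varepsilon=1/a$, and use $V$ as the set of variables. Introduce the test $\{(v_1,c_1),\dots,(v_a,c_a)\}$ whenever $v_1,\dots,v_a$ are distinct neighbours of some $u\in W$ and the values $f_{v_iu}(c_i)$ are pairwise distinct. There are polynomially many tests. A labelling that satisfies every edge hits at most one pair in each test.

Conversely, suppose that the system is not bad, as witnessed by $\varphi\colon V\to[q]$. For each $u\in W$, at most $a-1$ distinct values $f_{vu}(\varphi(v))$ occur among the neighbours $v$ of $u$. Labelling each $u$ with a most frequent value satisfies at least a fraction $1/(a-1)>\varepsilon$ of the edges.
\end{proof}

\subsection{Deadlines}

Let $N\geq2$ and $m\geq a$ be integers, and let $M:=Nm$. Call the elements of $[N]$ \defn{cells}. Suppose that for each cell $i$ and each \defn{sign} $\sigma\in\{-1,1\}$ we are given a list of integer \defn{deadlines}
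\[1\leq d_{i,\sigma}(1)\leq\dots\leq d_{i,\sigma}(m)\leq M.\]
Suppose also that some cells in $[2,N-1]$, no two consecutive, are designated as \defn{guards}. A \defn{choice} is a vector $x\in\{-1,1\}^N$ such that
\[x_{i+x_i}=-x_i\qquad\text{for every guard $i$.}\]
In words, each guard points to a neighbouring cell, which must point back. For a choice $x$, let
\[\nu_x(d):=|\{(i,r)\in[N]\times[m]:d_{i,x_i}(r)\leq d\}|.\]
These data form a \defn{deadline system} if
\begin{equation}\label{Dense}
\nu_x(d)\geq d\qquad\text{for every choice $x$ and every $d\in[0,M]$.}
\end{equation}
The \defn{surplus} of $x$ is the maximum of $\nu_x(d)-d$ over $d\in[0,M]$. Condition \eqref{Dense} is what keeps the chain reaction from the introduction going, whichever choice is made.

\begin{lem}\label{Deadlines}
For fixed $q$, given a test system, one can construct in polynomial time a deadline system such that:
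\begin{enumerate}[(a)]
\item if the test system is good, then some choice has surplus at most $1$, and
\item if the test system is bad, then every choice has surplus at least $a$.
\end{enumerate}
\end{lem}

\begin{proof}
For each variable $v$, form a block of cells $C(v,0),\dots,C(v,q)$ in this order, and insert a guard between $C(v,c-1)$ and $C(v,c)$ for each $c\in[2,q-1]$. Concatenate these blocks. For each $(v,c)\in V\times[q]$, consider the following two conditions on the signs:
\begin{align*}
\alpha(v,c)&:\quad c=1,\text{ or $C(v,c-1)$ has sign $1$};\\
\beta(v,c)&:\quad c=q,\text{ or $C(v,c)$ has sign $-1$}.
\end{align*}
The \defn{hosts} of these conditions are $C(v,c-1)$ and $C(v,c)$, respectively. The guards ensure that every choice satisfies at least one of $\alpha(v,c)$ and $\beta(v,c)$. Say that a choice \defn{selects} $(v,c)$ if it satisfies both.

Every choice selects at least one pair for each variable $v$: take the least $c$ for which $\beta(v,c)$ holds. Conversely, given an assignment $\varphi$, give $C(v,c)$ sign $1$ exactly when $c<\varphi(v)$. Give the guard between $C(v,c-1)$ and $C(v,c)$ sign $-1$ exactly when $c\leq\varphi(v)$. This is a choice, and it selects precisely the pairs hit by $\varphi$.

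We now fill the lists. Number the tests $0,\dots,J-1$. Consider test number $j$, say $\{(v_1,c_1),\dots,(v_a,c_a)\}$, and put $o:=2aj$. For each $i\in[a]$, each of the two conditions $\alpha(v_i,c_i)$ and $\beta(v_i,c_i)$ contributes one entry to each of the two lists of its host. The entry in the list for sign $\sigma$ is $o+i$ if the condition holds when the host has sign $\sigma$, and is $o+a+i$ otherwise.

At this point the two lists of each cell have equal length, and these lengths sum to $2aJ$ over all cells. Let $m$ be the larger of $a$ and the maximum length. Bring all lists to length $m$ by distributing the numbers in $[2aJ+1,M]$, putting each number into both lists of one cell. Then sort each list.

Fix a choice $x$ and the test above. Let $e_i:=1$ if $x$ selects $(v_i,c_i)$, and let $e_i:=0$ otherwise. In the lists picked by $x$, this test accounts for $1+e_i$ entries equal to $o+i$, and $1-e_i$ entries equal to $o+a+i$. Earlier tests account for exactly $o$ entries, each at most $o$. All other entries exceed $o+2a$. Hence, for $i\in[a]$,
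\begin{align*}
\nu_x(o+i)&=(o+i)+(e_1+\dots+e_i),\\
\nu_x(o+a+i)&=(o+a+i)+(e_{i+1}+\dots+e_a).
\end{align*}
Also, $\nu_x(d)=d$ for $d=0$ and for $d\in[2aJ,M]$. Thus \eqref{Dense} holds, and the surplus of $x$ is the maximum number of pairs that $x$ selects in a single test (or $0$ if there are no tests). Both (a) and (b) follow.
\end{proof}

\subsection{From Deadlines to Heaps}

The next lemma is the heart of the reduction.

\begin{lem}\label{Switch}
Given a deadline system, one can construct in polynomial time a heap $\HH$ with $O(M)$ jobs, $O(N)$ lanes and capacities at most $2M+a$, together with a schedule of $0$-cost $0$, such that:
\begin{enumerate}[(a)]
\item $\opt_0(\HH)=0$,
\item if some choice has surplus at most $1$, then $\opt_a(\HH)=0$, and
\item if every choice has surplus at least $a$, then $\opt_a(\HH)\geq a-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Each cell $i$ has one marked job $z_i$, with increment $0$. For each sign $\sigma$, it also has:
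\begin{itemize}
\item a chain $u_{i,\sigma}$ of \defn{up-jobs} $u_{i,\sigma}(1),\dots,u_{i,\sigma}(m)$, with increment $1$,
\item a \defn{hurdle} $h_{i,\sigma}$, with increment $0$, and
\item a chain $v_{i,\sigma}$ of \defn{down-jobs} $v_{i,\sigma}(m),\dots,v_{i,\sigma}(1)$, with increment $-1$.
\end{itemize}
We want the schedules to be exactly the linear orders such that, for all $i$ and $\sigma$,
\begin{gather}
u_{i,\sigma}(1)<\dots<u_{i,\sigma}(m)<h_{i,\sigma}<v_{i,\sigma}(m)<\dots<v_{i,\sigma}(1),\label{P1}\\
u_{i,\sigma}(m)<z_i<v_{i,\sigma}(m),\label{P2}\\
u_{i+\sigma,-\sigma}(m)<h_{i,\sigma}\quad\text{if $i$ is a guard.}\label{P3}
\end{gather}
To achieve this, list the jobs $u_{i,\sigma}(r)$ by increasing $r$, then all hurdles and marked jobs, and then the jobs $v_{i,\sigma}(r)$ by decreasing $r$. Assign intervals as follows.
\[
\begin{array}{c|c|c|c|c}
u_{i,-1},\ v_{i,-1}&u_{i,1},\ v_{i,1}&h_{i,-1}&z_i&h_{i,1}\\\hline
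{[5i+1,5i+2]}&[5i+3,5i+4]&\{5i+1\}&[5i+2,5i+3]&\{5i+4\}
\end{array}
\]
For each guard $i$, also add lane $5i$ to the intervals of $h_{i,-1}$ and $u_{i-1,1}(m)$, and add lane $5i+5$ to the intervals of $h_{i,1}$ and $u_{i+1,-1}(m)$. The relation $\prec$ then generates the same partial order as \eqref{P1}--\eqref{P3}.

Give each cell $i$ a \defn{rank} $\rho(i)$, where $\rho$ is a permutation of $[N]$ in which the guards receive the largest values. The jobs $u_{i,-\sigma}(r)$ and $v_{i,\sigma}(r)$ are called \defn{partners}. Define the capacities by
\[\theta(h_{i,\sigma}):=\rho(i)m,\qquad\theta(z_i):=2M+a,\]
\[\theta(u_{i,-\sigma}(r)):=\theta(v_{i,\sigma}(r)):=M+d_{i,\sigma}(r).\]

Loads have a convenient description. Given a schedule and a job $g$, let $\lambda_i^-(g)$ be the number of up-jobs of cell $i$ strictly before $g$, and let $\lambda_i^+(g)$ be the number of down-jobs of cell $i$ strictly after $g$. Cell $i$ contributes $\lambda_i^-(g)+\lambda_i^+(g)-2m$ to $\lambda(g)$. All its up-jobs precede $z_i$ and all its down-jobs follow $z_i$, so at least one of $\lambda_i^-(g)$ and $\lambda_i^+(g)$ equals $2m$. Hence
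\begin{equation}\label{Min}
\lambda(g)=\sum_{i=1}^N\min\{\lambda_i^-(g),\lambda_i^+(g)\}.
\end{equation}
In particular, the load of an early job is the number of up-jobs before it, and the load of a late job is the number of down-jobs after it.

\smallskip\noindent\emph{Proof of (a).}
By \eqref{P1} and \eqref{Min}, every hurdle has load at least $m$. The hurdles of the cell of rank 1 have capacity $m$, so $\opt_0(\HH)\geq0$. Now schedule the cells one at a time by increasing rank, ordering the jobs of cell $i$ as
\[u_{i,-1},\quad h_{i,-1},\quad u_{i,1},\quad z_i,\quad v_{i,-1},\quad h_{i,1},\quad v_{i,1}.\]
This respects \eqref{P3}, since the neighbours of a guard have smaller rank than it. Each hurdle has load $m$, and every other job has load at most $2m\leq M$. So this schedule has $0$-cost $0$.

\smallskip\noindent\emph{Proof of (b).}
Let $x$ be a choice with surplus at most 1. Schedule the jobs in five stages.
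\begin{enumerate}[1.]
\item For each cell $i$ by increasing rank, schedule the chain $u_{i,x_i}$ and then $h_{i,x_i}$.
\item Schedule the jobs $u_{i,-x_i}(r)$ by non-decreasing capacity, breaking ties by $r$.
\item Schedule the marked jobs.
\item Schedule the partners of the jobs in Stage 2, in the reverse order.
\item For each cell $i$ by decreasing rank, schedule $h_{i,-x_i}$ and then the chain $v_{i,-x_i}$.
\end{enumerate}
This respects \eqref{P1} and \eqref{P2}. A hurdle in Stage 5 follows all the up-jobs. For a guard $i$, the hurdle $h_{i,x_i}$ follows the chain $u_{i+x_i,-x_i}$, because $x_{i+x_i}=-x_i$ and cell $i+x_i$ has smaller rank than $i$. So \eqref{P3} holds too.

Only the marked jobs are central, and they have load $2M$ and $a$-cost $0$. Both hurdles of cell $i$ have load $\rho(i)m$. The other jobs in Stages 1 and 5 have load less than $M$. Suppose that the $\ell$-th job of Stage 2 has capacity $M+d$. Then $\ell\leq\nu_x(d)\leq d+1$. This job and its partner both have load $M+\ell-1\leq M+d$. Thus $\opt_a(\HH)\leq0$, and equality holds by (a).

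\smallskip\noindent\emph{Proof of (c).}
Suppose that some schedule has $a$-cost at most $a-2$. That is,
\begin{align}
\lambda(g)&\leq\theta(g)+a-2&&\text{for every job $g$,}\label{All}\\
\lambda(g)&\leq\theta(g)-2&&\text{for every central job $g$.}\label{Central}
\end{align}
We find a choice with surplus at most $a-1$.

\begin{clm}\label{Split}
Each cell has one early hurdle and one late hurdle.
\end{clm}
\begin{proof}
Use induction on the rank. Let cell $i$ have rank $\ell$, and assume the claim for all cells of smaller rank. Suppose that a hurdle $g$ of cell $i$ is central. Each cell of rank at most $\ell$ then has a whole chain of up-jobs before $g$ and a whole chain of down-jobs after $g$. By \eqref{Min}, $\lambda(g)\geq\ell m=\theta(g)$, contradicting \eqref{Central}.

Suppose that both hurdles of cell $i$ are early. The cells of rank at most $\ell$ then have $\ell+1$ early hurdles. Let $g$ be the last of these. It follows $\ell+1$ chains of up-jobs, so $\lambda(g)\geq(\ell+1)m\geq\theta(g)+a$, contradicting \eqref{All}. If both hurdles are late, then the first of the $\ell+1$ late hurdles precedes $\ell+1$ chains of down-jobs, which gives the same contradiction.
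\end{proof}

Define $x_i$ so that $h_{i,x_i}$ is early. Then all jobs in $u_{i,x_i}$ are early, and all jobs in $v_{i,-x_i}$ are late.

\begin{clm}\label{IsChoice}
The vector $x$ is a choice.
\end{clm}
\begin{proof}
Otherwise there is a guard $i$ with $x_{i+\sigma}=\sigma$, where $\sigma:=x_i$. Let $g$ be the last early hurdle. It follows the $N$ chains $u_{i',x_{i'}}$ for $i'\in[N]$. By \eqref{P3}, it also follows the chain $u_{i+\sigma,-\sigma}$, which is not one of them. So $\lambda(g)\geq M+m\geq\theta(g)+a$, contradicting \eqref{All}.
\end{proof}

For $i\in[N]$ and $r\in[m]$, call the partners $u_{i,-x_i}(r)$ and $v_{i,x_i}(r)$ a \defn{live pair} with deadline $d_{i,x_i}(r)$. So $\nu_x(d)$ counts the live pairs with deadline at most $d$.

\begin{clm}\label{Cascade}
In every live pair, the up-job is early and the down-job is late.
\end{clm}
\begin{proof}
Use induction on the deadline $d$. An up-job is never late and a down-job is never early. So suppose for a contradiction that some member $g$ of a live pair with deadline $d$ is central. Let $n_i$ be the number of live pairs in cell $i$ with deadline less than $d$. By induction and Claim~\ref{Split}, cell $i$ has at least $m+n_i$ early up-jobs and at least $m+n_i$ late down-jobs. By \eqref{Min}, Claim~\ref{IsChoice} and \eqref{Dense},
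\[\lambda(g)\geq\sum_{i=1}^N(m+n_i)=M+\nu_x(d-1)\geq M+d-1=\theta(g)-1.\]
This contradicts \eqref{Central}.
\end{proof}

Now fix $d\in[0,M]$. Consider the early hurdles, together with the up-jobs of the live pairs with deadline at most $d$. Let $g$ be the last of these jobs. By Claim~\ref{Cascade}, $g$ is early. It follows all $M$ jobs in the chains $u_{i,x_i}$, and at least $\nu_x(d)-1$ further up-jobs. Also, $\theta(g)\leq M+d$. By \eqref{All},
\[M+\nu_x(d)-1\leq\lambda(g)\leq M+d+a-2.\]
Thus $\nu_x(d)-d\leq a-1$ for every $d\in[0,M]$, as required.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{Main}]
Take a test system from Lemma~\ref{Tests}, and apply Lemmas~\ref{Deadlines} and~\ref{Switch} to obtain a heap $\HH$. Then $\opt_0(\HH)=0$. Moreover, $\opt_a(\HH)=0$ if the system is good, and $\opt_a(\HH)\geq a-1$ if it is bad.

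The numbers of jobs and lanes and the capacities are polynomially bounded, so Theorem~\ref{Realise} produces $P$, $U$ and $k$ in polynomial time. Obtain $G$ from $P$ by adding an independent set $A$ of $a$ vertices, each with neighbourhood $U$. Theorem~\ref{Realise} with $b=0$ shows that $\tw(G-A)=k$, and converts the schedule from Lemma~\ref{Switch} into an optimal tree-decomposition of $G-A$. With $b=a$, it shows that $\tw(G)=k$ if the system is good, and $\tw(G)\geq k+a-1$ if it is bad.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TwoApex}]
\TW{} is in NP. For $a=2$, the above construction maps a graph $H$ to a 2-apex graph $G$ and an integer $k$ such that $\tw(G)\leq k$ if and only if $H$ is 3-colourable.
\end{proof}

\section{Extensions}\label{Extensions}

This section records two further consequences of the construction. Given positive integer weights on the vertices of a graph, its \defn{weighted treewidth} is the minimum, over all tree-decompositions, of the maximum total weight of a bag. Marx, Pilipczuk and W\k{e}grzycki~\cite{MPW26} study this parameter on minor-closed classes. Our two apex vertices have the same neighbourhood, so they can be merged into one.

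\begin{thm}
Computing weighted treewidth is NP-hard on apex graphs, and thus on $K_6$-minor-free graphs, even if one vertex has weight $2$ and all others have weight $1$.
\end{thm}

\begin{proof}
Take $\HH$, $P$, $U$ and $k$ from the proof of Theorem~\ref{Main} with $a=2$. Let $G_1$ be $P$ plus a vertex $z$ of weight 2 with neighbourhood $U$, where all other vertices have weight 1. Let $G_2$ be $P$ plus two adjacent vertices $z_1,z_2$, each adjacent to all of $U$.

Replacing $z$ by $z_1$ and $z_2$ turns a tree-decomposition of $G_1$ into one of $G_2$, and turns bag weights into bag sizes. Conversely, given a tree-decomposition of $G_2$, put $z$ in each bag that contains both $z_1$ and $z_2$, and then delete $z_1$ and $z_2$. The bags containing $z$ form a subtree, and $\{z_1,z_2,u\}$ is a clique for each $u\in U$. So this is a tree-decomposition of $G_1$, and no bag weighs more than its former size.

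By Theorem~\ref{Realise}, the weighted treewidth of $G_1$ is therefore $\tw(G_2)+1=k+1+\opt_2(\HH)$, which is NP-hard to compute.
\end{proof}

Finally, we keep track of the size of the reduction. The Exponential Time Hypothesis asserts that, for some $\varepsilon>0$, 3-SAT with $n$ variables cannot be solved in time $O(2^{\varepsilon n})$.

\begin{thm}
Unless the Exponential Time Hypothesis fails, no algorithm decides whether an $n$-vertex $2$-apex graph has treewidth at most $k$ in time $2^{o(n^{1/4})}$, or in time $2^{o(\sqrt{k})}n^{O(1)}$.
\end{thm}

\begin{proof}
Under the hypothesis, 3-colourability of a graph $H$ cannot be decided in time $2^{o(|V(H)|+|E(H)|)}$~\cite{IPZ01}. By the linear-size reduction of Garey, Johnson and Stockmeyer~\cite{GJS76}, this remains true for graphs of maximum degree at most 4. Let $H$ be such a graph with $h$ vertices.

In the test system of Lemma~\ref{Tests}, each pair lies in at most four tests. So in Lemma~\ref{Deadlines} we have $N=O(h)$ and $m\leq8$. The resulting heap has $O(h)$ jobs, $O(h)$ lanes and capacities $O(h)$. By Theorem~\ref{Realise}, the final graph has $O(h^4)$ vertices and $k=O(h^2)$. Either algorithm would thus decide whether $H$ is 3-colourable in time $2^{o(h)}$.
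\end{proof}

\end{document}
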